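\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbf C}
\newcommand{\Et}{\widetilde{\mathcal E}_\eps}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Polygons are limits of Allen--Cahn solutions]{Polygons are limits of Allen--Cahn solutions, and De Giorgi's approximation of the elastica does not exclude corners}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49J45; Secondary 35B08, 35B25, 49Q20}
\keywords{$\Gamma$-convergence, Allen--Cahn equation, elastica, varifolds}

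\begin{abstract}
Let $W$ be an even double-well potential other than the sine-Gordon one, for instance the standard quartic. We prove that a finite planar network is a limit of solutions of the Allen--Cahn equation, up to adding finitely many double lines, if and only if it is stationary and its vertices are even. We also prove that every polygon is the limit phase of solutions with bounded energy, and that the $\Gamma$-limit of De Giorgi's approximation of the Euler elastica is finite on every piecewise smooth set. If the length term is dropped, the $\Gamma$-limit vanishes on all sets, for every even double-well potential.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the non-smooth sets that have finite energy in the sharp interface limit of the usual phase-field approximation of Euler's elastica. The approximation goes back to De Giorgi \cite{DG} and underlies many diffuse interface models of membranes and images. Let $\Omega\subset\R^2$ be open and bounded, and let $W$ be an even double-well potential such as $W(s)=(1-s^2)^2/4$. For $u\in W^{2,2}(\Omega)$ set
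\[
\mathcal P_\eps(u):=\int_\Omega\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\qquad
\mathcal W_\eps(u):=\frac1\eps\int_\Omega\Big(\eps\Delta u-\frac{W'(u)}\eps\Big)^2,
\]
and $\Et:=\mathcal P_\eps+\mathcal W_\eps$. These functionals equal $+\infty$ on the rest of $L^1(\Omega)$, and all $\Gamma$-limits are taken in $L^1(\Omega)$. We write $\ind_E:=2\chi_E-1$ and $c_0:=\int_{-1}^1\sqrt{2W}$.

We first recall what is known. By Modica and Mortola \cite{MM}, $\mathcal P_\eps$ $\Gamma$-converges to $c_0$ times the perimeter. For the quartic potential, R\"oger and Sch\"atzle \cite{RS} and Nagase and Tonegawa \cite{NT} proved that
\[
\Gamma\text{-}\lim_{\eps\to0}\Et(\ind_E)=c_0\int_{\Omega\cap\partial E}1+|\mathbf H_{\partial E}|^2\,d\mathcal H^1
\qquad\text{if }\Omega\cap\partial E\in C^2 .
\]
Sequences of bounded energy produce an integral varifold with square integrable curvature. Its multiplicity is odd on $\partial E$ and even elsewhere, so part of it may be invisible in the $L^1$-limit.

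Non-smooth sets were considered by Mugnai \cite{Mu}. For a variant of $\Et$ involving the full Hessian he proved that the limit interface has a tangent line at every point, and he identified the $\Gamma$-limit under boundary conditions. For $\Et$ he used the saddle solution of the Allen--Cahn equation
\begin{equation}\label{eq:ACeps}
\eps^2\Delta u=W'(u)
\end{equation}
to show that a cross has finite energy, and he suggested that all curvature varifolds can be reached. Crossings also appear in simulations \cite{ERR,BMO}. Describing the domain of the $\Gamma$-limit is stated as an open problem in \cite{RR}.

In these examples the interface is a union of immersed curves. For the sine-Gordon potential the same is true of all limits of solutions with bounded energy and Morse index, by the work of Liu and Wei \cite{LW} and of Chodosh and Mantoulidis \cite{CM}. One might therefore expect a corner to have infinite energy. We show that this fails for every other even potential.
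\begin{itemize}
\item Up to adding straight lines, stationarity and parity are the only restrictions on finite networks that are limits of solutions of \eqref{eq:ACeps} (Theorem \ref{thm:net}).
\item Every polygon is the limit phase of exact solutions with bounded energy (Theorem \ref{thm:poly}).
\item The $\Gamma$-limit of $\Et$ is finite on every piecewise smooth set (Theorem \ref{thm:gamma}).
\end{itemize}
We also show, this time including the sine-Gordon potential, that the term $\mathcal P_\eps$ cannot be dropped: the $\Gamma$-limit of $\mathcal W_\eps$ is zero on every set (Theorem \ref{thm:zero}). We do not compute the value of the $\Gamma$-limit of $\Et$ at a corner, and we do not decide which networks are limits without added lines.

The proof has three parts. First, we show that three interfaces bounding a large triangle deflect each other by an exponentially small, nonzero angle. This is an elliptic counterpart of inelastic soliton collisions, for which see \cite{MaMe}. It gives an open set of six-ray cones that are blow-downs of entire solutions. Second, such cones can be superposed. Third, an open set of relations leads to a Cauchy functional equation, whose solution shows that these cones generate all the others. Our gluing argument is a version of the end-to-end construction of Kowalczyk, Liu, Pacard and Wei \cite{KLPW}, and the linear theory follows del Pino, Kowalczyk and Pacard \cite{DKP}. We prove both in the form that we need.

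Sections \ref{sec:not} and \ref{sec:four} contain notation and known results. The main results are stated in Section \ref{sec:main}. The gluing lemmata are in Section \ref{sec:lem}, the deflection is computed in Section \ref{sec:six}, and the theorems are proved in Sections \ref{sec:alg} and \ref{sec:gamma}.

\section{Notation and preliminary results}\label{sec:not}

\subsection{General notation}
Throughout, $W\in C^\infty(\R)$ is even and nonnegative, vanishes only at $\pm1$, and satisfies $W'<0$ on $(0,1)$ and $W''(0)<0<W''(1)$. Replacing $(W,\eps)$ by $(W/b^2,\eps/b)$ divides $\mathcal P_\eps$, $\mathcal W_\eps$ and $c_0$ by $b$, so we assume $W''(1)=1$. We say that $W$ is \emph{sine-Gordon} if $W(s)=\pi^{-2}(1+\cos\pi s)$ on $[-1,1]$.

Let $H$ solve $H'=\sqrt{2W(H)}$, $H(0)=0$. Then $\int H'^2=c_0$, and there is $a>0$ with $H(t)=1-ae^{-t}+O(e^{-2t})$ as $t\to+\infty$. The operator $S:=-\partial_t^2+W''(H)$ has essential spectrum $[1,\infty)$ and simple eigenvalues
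\[
0=\lambda_0<\lambda_1<\dots<\lambda_q<1\qquad(q\geq0),
\]
with normalized eigenfunctions $\psi_j$. The function $\psi_0$ is a multiple of $H'$.

Points of the plane are written $z=(x,y)$. We put $\mathcal A(u):=\Delta u-W'(u)$ and $\LL_u:=\Delta-W''(u)$. The spaces $L^2_\gamma$ and $H^2_\gamma$ carry the weight $e^{\gamma|z|}$. Pointwise bounds written with $O(\cdot)$ also apply to derivatives; for solutions this follows from elliptic estimates.

A bounded open set $E$ is \emph{piecewise smooth with $n$ sides} if $\partial E$ consists of $n$ smooth compact embedded arcs that meet only at endpoints and have $E$ on exactly one side. An even number of sides then meet at each endpoint. If the arcs are segments, $E$ is a \emph{polygon}.

\subsection{Networks and varifolds}
A \emph{network} is a varifold $V$ that is a finite sum of segments and half-lines, with repetitions and overlaps allowed. For $\omega\in\mathbb S^1$ let $[\omega]$ be the half-line $\R^+\omega$. A \emph{cone} is a finite sum $\sum[\omega_j]$, and it is \emph{balanced} if $\sum\omega_j=0$. The pieces of $V$ having an endpoint at $z$ define a cone $\CC_z$. The network is stationary exactly when every $\CC_z$ is balanced. We call it \emph{even} if every $\CC_z$ has an even number of terms. In that case its \emph{odd part}, where the multiplicity is odd, bounds two complementary sets, the \emph{phases} of $V$.

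We call $V$ \emph{realizable} if there are solutions $u_\eps:\R^2\to[-1,1]$ of \eqref{eq:ACeps} such that, locally as $\eps\to0$, the energy densities converge to $c_0\mu_V$ and the diffuse varifolds
\[
\phi\mapsto c_0^{-1}\int\phi\big(z,(\nabla u_\eps)^\perp\big)\,\eps|\nabla u_\eps|^2\,dz
\]
converge to $V$. By Hutchinson and Tonegawa \cite[Theorem 1]{HT}, such a limit is stationary, and its odd part is the boundary of the limit phase. Hence a realizable network is stationary and even.

\subsection{Multiple-end solutions}
A solution $U:\R^2\to[-1,1]$ of $\mathcal A(U)=0$ is a \emph{multiple-end solution} if there are distinct unit vectors $\omega_1,\dots,\omega_{2n}$, affine functions $t_j$ with $\nabla t_j$ a unit normal to $\omega_j$, and $\gamma>0$, such that
\[
U=H(t_j)+O(e^{-\gamma|z|})\quad\text{on }\{z:\omega_j\cdot z=\max_i\omega_i\cdot z\}.
\]
By \cite{DKP} this agrees with the usual notion. We call $\omega_j$ an \emph{end}, $H(t_j)$ its \emph{profile}, and $\sum[\omega_j]$ the \emph{cone of $U$}. The stress tensor
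\[
T:=\big(\tfrac12|\nabla U|^2+W(U)\big)\mathrm{Id}-\nabla U\otimes\nabla U
\]
is divergence free, and its flux through the $j$-th end is $c_0\omega_j$ (see \cite{G1}). In particular the cone of $U$ is balanced.

Choose cut-off functions $\chi_j$ with disjoint supports in narrow cones around the $\omega_j$, vanishing near $0$, homogeneous of degree $0$ for $|z|\geq1$, and equal to $1$ there near $\R^+\omega_j$. Let $D$ be the space of functions $\sum\chi_jf_jH'(t_j)$, where each $f_j$ is an affine function of $\omega_j\cdot z$. For $\phi\in H^2_\gamma\oplus D$ we call $f_j$ the \emph{datum} of $\phi$ on the $j$-th end. It describes an infinitesimal motion of the line $\{t_j=0\}$: the slope of $f_j$ turns the line, and the constant term shifts it.

A \emph{Jacobi field} is a solution of $\LL_U\phi=0$ in $H^2_\gamma\oplus D$, for some $\gamma>0$. We say that $U$ is \emph{nondegenerate} if no nonzero Jacobi field decays exponentially.

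\section{Known results on four-end solutions}\label{sec:four}

The following statement collects results of Gui \cite{G2}, of del Pino, Kowalczyk and Pacard \cite{DKP}, and of Kowalczyk, Liu and Pacard \cite{KLP}.

\begin{theorem}\label{thm:four}
Every four-end solution $U$ is nondegenerate. After a rigid motion it is even in $x$ and $y$, its ends are $(\pm\cos\theta,\pm\sin\theta)$ with $\theta\in(0,\pi/2)$, and $U_xU_y<0$ in the open first quadrant. These even solutions form a smooth one-dimensional manifold, whose tangent vectors are Jacobi fields. The function $\theta$ is smooth on this manifold and maps the component of the saddle solution onto $(0,\pi/2)$.
\end{theorem}

We call a four-end solution \emph{regular} if $d\theta\neq0$ there. By Sard's theorem, almost every $\theta$ is the angle of a regular solution. A regular solution has four Jacobi fields given by the two translations, the rotation, and the variation of $\theta$. The rotation turns adjacent ends in the same sense, and the variation of $\theta$ turns them in opposite senses. This gives the following facts about the span of the four fields.
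\begin{itemize}
\item[(R1)] The data on two adjacent ends can be prescribed arbitrarily.
\item[(R2)] Opposite ends turn by the same angle. The difference of their shifts depends only on the two turning angles.
\end{itemize}

\section{Main results}\label{sec:main}

Our first result determines the finite limit interfaces up to straight lines.

\begin{theorem}\label{thm:net}
Assume that $W$ is not sine-Gordon. For a network $V$ the following are equivalent:
\begin{itemize}
\item[(i)] $V$ is stationary and even;
\item[(ii)] $V+2\Lambda$ is realizable for some finite sum $\Lambda$ of straight lines.
\end{itemize}
\end{theorem}

The added lines have even multiplicity, so they do not change the phases. The next result shows that the phase boundary alone need not be stationary at all.

\begin{theorem}\label{thm:poly}
Assume that $W$ is not sine-Gordon. There is $K=K(W)$ such that, for every polygon $E$ with $n$ sides, there are entire solutions $u_\eps$ of \eqref{eq:ACeps} with $u_\eps\to\ind_E$ in $L^1_{\rm loc}(\R^2)$ and, for every bounded open $\Omega$,
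\[
\mathcal W_\eps(u_\eps)=0,\qquad\limsup_{\eps\to0}\mathcal P_\eps(u_\eps)\leq Kn\diam\Omega .
\]
\end{theorem}

\begin{theorem}\label{thm:gamma}
Assume that $W$ is not sine-Gordon. There is $K=K(W)$ such that every piecewise smooth $E\subset\subset\Omega$ with $n$ sides satisfies
\[
\Gamma\text{-}\limsup_{\eps\to0}\Et(\ind_E)\leq c_0\int_{\partial E}1+|\mathbf H_{\partial E}|^2\,d\mathcal H^1+Kn\diam\Omega .
\]
Here the curvature is integrated over the sides only.
\end{theorem}

\begin{remark}
For the Hessian functional studied in \cite{Mu}, a set with a corner has infinite limit energy, by \cite[Theorem 4.1]{Mu}. For the sine-Gordon potential the cone of every multiple-end solution is a sum of lines \cite{LW}, so our construction cannot start.
\end{remark}

The last result needs no restriction on $W$.

\begin{theorem}\label{thm:zero}
Let $E\subset\Omega$ be measurable and let $0\leq\lambda_\eps\to0$. There are entire solutions $u_\eps$ of \eqref{eq:ACeps} with $u_\eps\to\ind_E$ in $L^1(\Omega)$ and $\lambda_\eps\mathcal P_\eps(u_\eps)\to0$. Consequently
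\[
\Gamma\text{-}\lim_{\eps\to0}\,(\lambda_\eps\mathcal P_\eps+\mathcal W_\eps)(\ind_E)=0 .
\]
\end{theorem}

\section{Preliminary lemmata}\label{sec:lem}

\subsection{Linear theory}

\begin{lemma}\label{lem:lin}
There is $\gamma_0=\gamma_0(W)\in(0,1/4]$ such that the following holds for every multiple-end solution $U$.
\begin{itemize}
\item[(a)] Let $U_*$ be smooth, let $U-U_*$ decay exponentially, and let $\mathcal A(U_*)=O(e^{-\gamma'|z|})$. Then $U-U_*=O(e^{-\gamma|z|})$ whenever $\gamma<\gamma'$ and $\gamma\leq\gamma_0$.
\item[(b)] If $U$ is nondegenerate and $\gamma>0$ is small, then $\LL_U:H^2_\gamma\oplus D\to L^2_\gamma$ is onto.
\end{itemize}
\end{lemma}

\begin{proof}
Consider first the model equation $\Delta w-W''(H(t))w=g$ in coordinates $(s,t)$. Let $\Pi$ be the projection of $L^2(dt)$ onto $\R H'$. The operator $\mathcal M:=-\Delta+W''(H(t))+\Pi$ is positive definite. If $|\nabla\rho|\leq\gamma_0$, then $e^\rho\mathcal Me^{-\rho}-\mathcal M$ has norm $O(\gamma_0)$ from $H^1$ to $H^{-1}$, because $H'=O(e^{-|t|})$. As in \cite{CT}, for small $\gamma_0$ it follows that $\mathcal M:e^{-\rho}H^2\to e^{-\rho}L^2$ has a uniformly bounded inverse. A solution $w\in e^{-\rho}H^2$ therefore splits as
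\begin{equation}\label{eq:split}
w=f(s)H'(t)-\mathcal M^{-1}(1-\Pi)g,\qquad f''H'=\Pi g .
\end{equation}
In particular $H(t)$ is nondegenerate.

Let $\rho$ be radial with $0<\alpha\leq\rho'\leq\gamma_0$. If $w$ vanishes for $s\leq0$, then \eqref{eq:split} and Hardy's inequality for $f$ give $\|e^\rho w\|_{H^2}\leq C_\alpha\|e^\rho g\|_{L^2}$. For general $w\in e^{-\rho}H^2$, apply this bound to each $\chi_jw$, and apply the corresponding bound for $\Delta-1$ to $\chi_0w$, where $\chi_0:=1-\sum\chi_j$. The commutators and the errors in the potential tend to zero at infinity. Hence, for some $R$,
\begin{equation}\label{eq:apriori}
\|e^\rho w\|_{H^2}\leq C\big(\|e^\rho\LL_Uw\|_{L^2}+\|e^\rho w\|_{L^2(B_R)}\big),
\end{equation}
uniformly in $\rho$. This remains true if $W''(U)$ is changed by a bounded function tending to zero at infinity.

(a) The function $w=U-U_*$ solves such a perturbed equation with right-hand side $-\mathcal A(U_*)$. It belongs to $H^2_\alpha$ for some small $\alpha>0$. Use \eqref{eq:apriori} with $\rho=\min(\gamma|z|,\alpha|z|+n)$ and let $n\to\infty$.

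(b) By \eqref{eq:apriori} and nondegeneracy, $\|w\|_{H^2_\gamma}\leq C\|\LL_Uw\|_{L^2_\gamma}$. By duality, every $g\in L^2_\gamma$ equals $\LL_U\phi$ for some $\phi\in H^2_{-\gamma}$. Away from a tubular neighborhood of the ends we have $W''(U)\geq1/2$, and the far part of the support of $\chi_0$ lies at distance at least $c|z|$ from the ends. For small $\gamma$, Agmon's estimate thus shows that $\phi$ is in $H^2_\gamma$ on that support. So $\chi_j\phi$ solves the model equation with right-hand side in $L^2_\gamma$. By \eqref{eq:split} it is the sum of $\chi_jf_jH'(t_j)$, with $f_j$ affine, and an element of $H^2_\gamma$.
\end{proof}

\subsection{Gluing}
Let $\mathcal N$ be an even network whose pieces, now called \emph{edges}, meet only at their endpoints, the \emph{vertices}. Assume that its half-lines have distinct directions. Fix a phase of $\mathcal N$ and a set $\mathcal I$ of its half-lines.

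A \emph{configuration} assigns to each vertex $P$ and each large $L$ a solution $U_P$. This is a fixed nondegenerate multiple-end solution, translated by $LP+O(1)$. We require that the ends of $U_P$ point along the edges at $P$, that its signs agree with the chosen phase, and that the solutions at the two endpoints of a segment $e$ have the same profile $H(t_e)$ along $e$.

The configuration is \emph{unobstructed} if the following problem is solvable. Given affine functions $b_e$ on the segments and on the elements of $\mathcal I$, find Jacobi fields $J_P$ of $U_P$ whose data differ by $b_e$ on each segment and equal $b_e$ on each $e\in\mathcal I$. The solution must be linear in $b$ and of norm at most $L^C|b|$.

Inserting vertices of degree two, with $U_P=H(t_e)$, preserves these properties. We may therefore assume:
\begin{itemize}
\item[(V)] for each edge $e$ and each vertex $P\notin e$, the function $|z-P|-\min_{P'}|z-P'|$ has a positive infimum on $e$.
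\end{itemize}
To obtain (V), first cut the half-lines along a very large circle. Then cut the segments along small circles of equal radius around the vertices, and subdivide their middle parts finely. The closed disc having a segment as its diameter then contains no further vertex.

Let $\varrho(z):=\min_P|z-LP|$ and $Z_P:=\{|z-LP|\leq\varrho+\beta L\}$, with $\beta>0$ small. The set $Z_P$ is star-shaped about $LP$. By (V), its points are at distance at least $c(L+|z|)$ from the edges of $L\mathcal N$ not issuing from $LP$. Choose a partition of unity $\zeta_P=\zeta_P^1(z/L)$, with $\zeta^1_P$ fixed and with bounded derivatives, such that $\zeta_P$ is supported in $Z_P$. We write $\OO$ for any function that is $O(e^{-c(L+|z|)})$ for some $c>0$. On $Z_P\cap Z_{P'}$, both $U_P$ and $U_{P'}$ equal the common profile, or the same constant $\pm1$, up to $\OO$. Hence
\[
u_*:=\sum\zeta_PU_P\quad\text{satisfies}\quad u_*=U_P+\OO\ \text{ on }Z_P,\qquad\mathcal A(u_*)=\OO .
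\]

\begin{proposition}\label{prop:glue}
Consider an unobstructed configuration. Let $\bar u=u_*+\OO$ satisfy $|\mathcal A(\bar u)|\leq Ce^{-\nu L}$, and let $0<\nu'<\nu$. For large $L$, and for all angles $\alpha=(\alpha_e)_{e\in\mathcal I}$ with $|\alpha|\leq e^{-\nu L}$, there are a nondegenerate multiple-end solution $u$ and a diffeomorphism $\Phi$ with
\[
\|u\circ\Phi-\bar u\|_{H^2(\R^2)}+\|D\Phi-\mathrm{Id}\|_\infty\leq e^{-\nu'L}.
\]
The map $\Phi$ is the identity outside $L\mathcal V$, where $\mathcal V$ is any prescribed union of truncated cones around the far parts of the half-lines. The ends of $u$ are the directions of the half-lines, turned by at most $e^{-\nu'L}$, and by exactly $\alpha_e$ if $e\in\mathcal I$. If $U_P$, $J_P$ and $\bar u$ depend continuously on $L$, the ends depend continuously on $(L,\alpha)$.
\end{proposition}

\begin{proof}
Let $\mathsf X$ and $\mathsf Y$ be $H^2$ and $L^2$ with the weight $e^{\gamma\varrho}$. The number $\gamma>0$ is small, and $L$ is large depending on $\gamma$. The constant $C$ in $e^{C\gamma L}$ below does not depend on $\gamma$.

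\emph{Step 1: the linear problem.} Given $g\in\mathsf Y$, let $g_P$ be its restriction to the Voronoi cell $\{\varrho=|z-LP|\}$. By Lemma \ref{lem:lin}, centered at $LP$, we can solve $\LL_{U_P}\phi_P=g_P$ with $\phi_P=\phi_P^0+\phi_P^1\in H^2_\gamma\oplus D$. After adding Jacobi fields, the data agree on every segment and vanish on $\mathcal I$, and the norms are at most $L^C\|g\|_{\mathsf Y}$. Put $\psi:=\sum(\phi^0_P+\zeta_P\phi^1_P)$. Then
\begin{align*}
\LL_{\bar u}\psi-g={}&\sum_P\big(W''(U_P)-W''(\bar u)\big)(\phi_P^0+\zeta_P\phi_P^1)\\
&-\sum_P(1-\zeta_P)\LL_{U_P}\phi_P^1+\sum_P[\Delta,\zeta_P]\phi^1_P .
\end{align*}
In the first sum the coefficient is $\OO$ on $Z_P$, while outside $Z_P$ we have $e^{\gamma\varrho}\leq e^{-\gamma\beta L}e^{\gamma|z-LP|}$. The second sum is $L^C\|g\|_{\mathsf Y}\,\OO$, since $\LL_{U_P}\phi_P^1$ decays exponentially away from $LP$. The third sum vanishes near the edges, where the two relevant functions $\phi^1_P$ coincide, and it is $L^C\|g\|_{\mathsf Y}\,\OO$ elsewhere. Thus
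\begin{equation}\label{eq:param}
\|\LL_{\bar u}\psi-g\|_{\mathsf Y}\leq e^{-c\gamma L}\|g\|_{\mathsf Y}.
\end{equation}

\emph{Step 2: moving the ends.} For each half-line $e$ take a cut-off $\xi_e=\xi_e^1(z/L)$, supported in $L\mathcal V$ and equal to $1$ on a smaller truncated cone around $e$, with $|\nabla^j\xi^1_e|\leq C(1+|z|)^{-j}$. For a small family $X=(X_e)$ of Killing fields let
\[
\Phi_X(z):=z+\sum\xi_e(z)\big(\exp(X_e)z-z\big),\qquad
F(X,\phi):=\mathcal A\big((\bar u+\phi)\circ\Phi_X^{-1}\big)\circ\Phi_X .
\]
Thus $F$ is the Allen--Cahn operator of the pulled-back metric, applied to $\bar u+\phi$. Outside a ball of radius $CL$, this metric is Euclidean except on a set where $\bar u=\pm1+\OO$. So $F$ is a $C^2$ map into $\mathsf Y$, for $\phi\in\mathsf X$, with first and second derivatives bounded by $e^{C\gamma L}$. With $\widetilde X:=\sum\xi_eX_e$ we have
\[
DF(0,0)(X,\phi)=\LL_{\bar u}(\phi-\widetilde X\cdot\nabla\bar u)+\widetilde X\cdot\nabla\mathcal A(\bar u).
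\]
Given $g$, let $f_e$ be the datum of $\psi$ on the half-line $e$. Choose $X_e$ linearly in $f_e$ with $X_e\cdot\nabla t_e=-f_e$, and set $\mathcal Gg:=(X,\psi+\widetilde X\cdot\nabla\bar u)$. The non-decaying terms cancel, so the second component lies in $\mathsf X$, and $\|\mathcal G\|\leq e^{C\gamma L}$. By \eqref{eq:param}, $\|DF(0,0)\mathcal G-\mathrm{Id}\|\leq1/4$.

\emph{Step 3: the nonlinear problem.} Let $X^\alpha$ consist of the prescribed rotations on $\mathcal I$ and of zeros elsewhere. Fix $\nu''\in(\nu',\nu)$. Interpolating between $|\mathcal A(\bar u)|\leq Ce^{-\nu L}$ and $\mathcal A(\bar u)=\OO$ gives $\|F(X^\alpha,0)\|_{\mathsf Y}=o(e^{-\nu''L})$ for small $\gamma$. Hence
\[
g\mapsto g-F\big((X^\alpha,0)+\mathcal Gg\big)
\]
is a contraction of the ball of radius $e^{-\nu''L}$ in $\mathsf Y$. Its fixed point gives $(X,\phi)$, and $u:=(\bar u+\phi)\circ\Phi_X^{-1}$ has the stated bounds and ends. Since $\sup|u|\leq1+o(1)$, the maximum principle gives $|u|\leq1$. For fixed $g$, all the operations above are continuous in $(L,\alpha)$. So the fixed point of this uniform contraction is continuous as well.

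Finally, $DF$ is onto at the solution. Every test function is therefore of the form $\LL_u\dot u$, with $\dot u$ of at most linear growth. An exponentially decaying Jacobi field is orthogonal to all such functions, so it vanishes.
\end{proof}

\begin{proposition}\label{prop:sum}
Let $\CC_1,\dots,\CC_n$ be cones of nondegenerate multiple-end solutions, and let $z_1,\dots,z_n\in\R^2$. Then $V=\sum(z_i+\CC_i)$ is realizable. The solutions can be chosen to converge to $\ind_E$ in $L^1_{\rm loc}$, where $E$ is either phase of $V$.
\end{proposition}

\begin{proof}
By a diagonal argument, we may move each $z_i+\CC_i$ by an arbitrarily small rigid motion. We may thus assume that half-lines of different cones are not parallel, avoid the other centers, and meet only at double points, at angles of regular four-end solutions. Regard the centers and the double points as vertices, and orient the edges away from the centers.

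At $Lz_i$ place the given solution. At each double point take a regular four-end solution. Choose all signs according to $E$, which is possible because $W$ is even. In a four-end solution, the offset between the asymptotic lines of two opposite ends does not depend on its position. Starting from a center and adding these offsets, we obtain the profiles of all edges along each half-line. We then translate each four-end solution so that it matches the profiles of its two incoming edges. This defines a configuration.

It is unobstructed, with $\mathcal I=\emptyset$. Take $J_P=0$ at the centers, and use (R1) to prescribe the data on the incoming edges at each double point. By (R2), the slopes can first be determined successively along each half-line, and then the constant terms can be determined in the same way.

Apply Proposition \ref{prop:glue} with $\bar u=u_*$ and $L=1/\eps$. The functions $u_\eps(z):=u(z/\eps)$ have the same limits as $u_*(z/\eps)$, which are the required ones.
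\end{proof}

\section{An open set of six-end cones}\label{sec:six}

\begin{proposition}\label{prop:open}
Assume that $W$ is not sine-Gordon. There is a nonempty relatively open subset of $\{(\omega_1,\dots,\omega_6)\in(\mathbb S^1)^6:\sum\omega_j=0\}$ on which $\omega_2\neq\pm\omega_3$, $\omega_4\neq\pm\omega_5$, and $\sum[\omega_j]$ is the cone of a nondegenerate six-end solution.
\end{proposition}

We glue three four-end solutions at the vertices of a tall isosceles triangle. Its sides have directions $(1,0)$ and $(\pm\kappa,k)$, where $\kappa=\sin\delta$ and $k=\cos\delta$. Put $M:=3/\gamma_0$. The angle $\delta>0$ is small in terms of $W$ only. In particular we require
\begin{equation}\label{eq:small}
\kappa\leq\frac{\gamma_0}8,\qquad\frac{\kappa(M+2)}k<\min\Big\{\frac{\mu_*}{100},\,k-\sqrt{\lambda_q}\Big\},
\end{equation}
where $\mu_*$ is the smallest of $1/2,\sqrt{\lambda_1},\dots,\sqrt{\lambda_q}$. Constants may depend on $\delta$.

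\subsection{Choice of the angle}
For $|\mathrm{Re}\,\zeta|<1/2$ let $f_\zeta$ be the Jost solution of $Sf=(1-\zeta^2)f$ with $f_\zeta(y)=e^{\zeta y}(1+O(e^{-y}))$ as $y\to+\infty$. It is analytic in $\zeta$, and so is the Wronskian $w(\zeta)$ of $f_\zeta(y)$ and $f_{-\zeta}(-y)$.

If $w\equiv0$, then taking $\zeta$ imaginary shows that the potential $W''(H)-1$ is reflectionless. If moreover $q=0$, its only bound state has energy $-1$. By inverse scattering \cite{DT}, an even potential with these properties equals $-2\cosh^{-2}y$. Then $H'$ is a multiple of $1/\cosh y$, and $W$ is sine-Gordon.

We can therefore fix a small $\delta$ such that
\begin{equation}\label{eq:wron}
q\geq1\quad\text{or}\quad w(\kappa)\neq0,
\end{equation}
and such that there are regular four-end solutions $U$, with ends $\pm(1,0)$ and $\pm(\kappa,k)$, and $\widehat U$, with ends $(\pm\kappa,\pm k)$. Put $d:=kx-\kappa y$. After translations and changes of sign, the profiles of $U$ along $(1,0)$ and $(\kappa,k)$ are $H(y)$ and $H(d)$. Likewise $\widehat U$ is even in $x$, and its two lower profiles are $H(\pm kx-\kappa y)$.

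\subsection{Asymptotics of the four-end solutions}
Let $U_*$ be obtained by interpolating the four profiles of $U$ in narrow cones around the bisectors of its ends. Then $\mathcal A(U_*)=O(e^{-|z|/2})$, so $U-U_*=O(e^{-\gamma_0|z|})$ by Lemma \ref{lem:lin}(a). This gives
\begin{equation}\label{eq:rough}
\begin{aligned}
U&=H(d)+O(e^{-\gamma_0y})&&\text{for }y\geq0,\\
U&=H(y)+O(e^{-\gamma_0d})&&\text{for }d\geq0,\\
U&=H(y)+H(d)-1+O(e^{-\gamma_0|z|})&&\text{for }x,y\geq0.
\end{aligned}
\end{equation}

For $\widehat U$ take $U_*=H(kx-\kappa y)+H(-kx-\kappa y)-1$ below its horizontal axis of symmetry and the mirror image above it, interpolating in a strip of unit width. For $y\leq0$ the error $\mathcal A(U_*)$ is bounded by the product of the two tails. It is therefore $O(e^{-\max(2\kappa|y|,\,k|x|)})=O(e^{-1.9\kappa|z|})$. In the strip it is $O(e^{-k|x|})$. Lemma \ref{lem:lin}(a) yields
\begin{equation}\label{eq:apex}
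\widehat U=H(kx-\kappa y)+H(-kx-\kappa y)-1+O(e^{-1.85\kappa|z|})\qquad\text{for }y\leq|x|.
\end{equation}

We need finer information on $U$ along the end $(1,0)$. Let $\chi(y)$ be smooth, equal to $0$ for $y\leq0$ and to $1$ for $y\geq1$. For $x\geq0$ write
\[
U=H(y)+p+r,\qquad p:=\chi(y)(H(d)-1).
\]
By \eqref{eq:rough},
\begin{equation}\label{eq:r}
r=O(e^{-\gamma_0|z|})\ \text{ for }y\geq0,\qquad r=O(e^{-\gamma_0(kx+\kappa|y|)})\ \text{ for }y\leq0.
\end{equation}
Define
\[
m(x):=\int_\R\chi(y)e^{\kappa y}r(x,y)\,dy,\qquad h:=(S-k^2)(\chi e^{\kappa y}).
\]
The function $h$ is supported in $\{y\geq0\}$ and is $O(e^{-(1-\kappa)y})$.

\begin{lemma}\label{lem:alt}
One of the following holds as $x\to\infty$.
\begin{itemize}
\item[(I)] There are $j\geq1$ and $a_1\neq0$ such that, with $\mu:=\sqrt{\lambda_j}<k$,
\[
r(x,\cdot)=a_1e^{-\mu x}\psi_j+o(e^{-\mu x})\quad\text{in }H^1(\R).
\]
\item[(II)] With $\mu:=k$, we have $\|r(x,\cdot)\|_{H^1}\leq Ce^{-\mu x}$, and there is $\mathcal R\neq0$ with
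\[
m(x)=-\frac{a\kappa\mathcal R}k\,xe^{-kx}+O(e^{-kx}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $r_{xx}-Sr=W'(H+p+r)-W'(H)-W''(H)r-\Delta p$, where $H=H(y)$. For $y\geq1$ we have $\Delta p=W'(1+p)$, and
\[
W'(H+p)-W'(H)-W'(1+p)=(W''(H)-1)p+O(e^{-y}p^2).
\]
Since $p=-a\chi e^{-d}+O(e^{-2d})$, it follows that
\begin{equation}\label{eq:req}
r_{xx}-Sr=-ae^{-kx}h+g,\qquad|g|\leq C\big(r^2+|p||r|+\chi_{\{y\geq0\}}e^{-y-2d}\big).
\end{equation}
By \eqref{eq:r} and \eqref{eq:small}, the last two terms are $O(e^{-(k+\gamma_0/2)x})$ in $L^2(dy)$ and in $L^1(e^{\kappa y}dy)$.

The number $k^2$ is not in the spectrum of $S$. Let $\widetilde\psi:=(k^2-S)^{-1}h$. Then $\psi:=\chi e^{\kappa y}+\widetilde\psi$ solves $S\psi=k^2\psi$, and $\widetilde r:=r+ae^{-kx}\widetilde\psi$ solves $\widetilde r_{xx}-S\widetilde r=g$.

Suppose that $\|r(x,\cdot)\|_{H^1}\leq Ce^{-\nu x}$ for some $\nu\in(0,k]$. By \eqref{eq:r} this holds for small $\nu$. Then $\|g\|_{L^2}\leq Ce^{-\nu_1x}$, with $\nu_1=\min(2\nu,k+\gamma_0/2)$. Decompose $\widetilde r$ along the spectrum of $S$ and use that it decays. For every $\nu_2<\min(\nu_1,1)$ we find that $\widetilde r$ is a combination of the modes $e^{-\sqrt{\lambda_j}x}\psi_j$ with $0<\sqrt{\lambda_j}\leq\nu_2$, up to an error $O(e^{-\nu_2x})$. The error is measured first in $L^2(dy)$ and then, by interior estimates, in $H^1(dy)$. If one of these modes is present, (I) holds. Otherwise we repeat the argument with a larger $\nu$. After finitely many steps we obtain either (I) or
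\begin{equation}\label{eq:jost}
r=-ae^{-kx}\widetilde\psi+O(e^{-(k+c)x})\quad\text{in }H^1(dy).
\end{equation}

Assume \eqref{eq:jost}. We claim that $q=0$. We have $e^{kx}U_x(x,\cdot)\to ak\psi$ locally uniformly. Since $\psi$ decays at $-\infty$, Sturm's oscillation theorem shows that it has $q+1$ zeros, all simple. Let $Q$ be the open quadrant bounded by the symmetry axes of $U$ that contains the end $(1,0)$. By Theorem \ref{thm:four} and the maximum principle, some directional derivative $\Theta$ of $U$ is positive on $\overline Q$ except at the corner. Moreover $U_x$ is positive on one side of $Q$ and negative on the other.

If $U_x$ vanished on the whole boundary of a component $Q'$ of $Q\cap\{U_x\neq0\}$, the argument of \cite{BCN} would give
\[
\int_{Q'}\eta^2\Theta^2\Big|\nabla\frac{U_x}\Theta\Big|^2\leq4\int U_x^2|\nabla\eta|^2
\]
for every test function $\eta$ vanishing near the corner. Logarithmic cut-offs at the corner and at infinity would force $U_x/\Theta$ to be constant on $Q'$, which is impossible. Hence $Q\cap\{U_x>0\}$ and $Q\cap\{U_x<0\}$ are connected, and each reaches a side of $Q$. If $\psi$ had two zeros, $Q$ would contain three horizontal half-lines on which $U_x$ has alternating signs. Joining the outer two inside their nodal domain would separate the middle one from $\partial Q$. This contradiction proves that $q=0$.

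Now $\psi=f_\kappa+\mathcal Rf_{-\kappa}$ for some $\mathcal R$, and $\psi$ is a multiple of $f_{-\kappa}(-y)$. So $\mathcal R\neq0$ by \eqref{eq:wron}. Integration by parts gives $\int h\psi=-2\kappa\mathcal R$. By \eqref{eq:r} and \eqref{eq:jost}, the term $\int\chi e^{\kappa y}r^2$ is $O(e^{-(k+c)x})$. Multiplying \eqref{eq:req} by $\chi e^{\kappa y}$ and integrating, we find
\[
m''-k^2m=-ae^{-kx}\int h\psi+O(e^{-(k+c)x})=2a\kappa\mathcal Re^{-kx}+O(e^{-(k+c)x}).
\]
Since $m$ is bounded, (II) follows.
\end{proof}

\subsection{The six-end solution}
Let $\mathcal N$ be the union of the three lines spanned by the sides of the triangle with vertices $P_\pm=(\pm1,0)$ and $P_0=(0,k/\kappa)$. The triangle is acute, so (V) holds. Put
\[
U_\pm(x,y):=U(L\mp x,y),\qquad d_\pm:=k(L\mp x)-\kappa y,\qquad U_0:=\widehat U(\cdot-LP_0).
\]
This is a configuration, with profiles $H(y)$ and $H(d_\pm)$ on the sides. Let $\mathcal I$ consist of the two upper half-lines and the left horizontal one. Using (R1) at $P_0$, $P_-$, $P_+$, in this order, shows that the configuration is unobstructed.

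Let $\eta=\eta^1(z/L)$ be a smooth cut-off, even in $x$, that vanishes where $ky-\kappa|x|\leq ML$ and equals $1$ where $ky-\kappa|x|\geq(M+1)L$. Define
\[
\bar u:=(1-\eta)\big(U_++U_--H(y)\big)+\eta\,U_0 .
\]
On $Z_{P_\pm}$ we have $d_\mp\geq c(L+|z|)$, so $U_\mp=H(y)+\OO$. At the points of $Z_{P_\pm}$ where $\eta>0$, both $U_\pm$ and $U_0$ equal $H(d_\pm)+\OO$. On $Z_{P_0}$ we have $y\geq c(L+|z|)$, so \eqref{eq:rough} and \eqref{eq:apex} give $\bar u=U_0+\OO$. Hence $\bar u=u_*+\OO$.

We claim that
\begin{equation}\label{eq:err}
|\mathcal A(\bar u)|\leq Ce^{-7\mu L/4}.
\end{equation}
Let $v_\pm:=U_\pm-H(y)$. Then $|\mathcal A(U_++U_--H(y))|\leq C|v_+v_-|$. By Lemma \ref{lem:alt}, $|U-H(y)|\leq C(e^{-\mu x}+e^{-d})$ for $x\geq0$. Consider a point where $\eta<1$, and use \eqref{eq:small}. If $|x|\leq L$, then $|v_\pm|\leq Ce^{-\mu(L\mp x)+\mu L/100}$. If $\pm x\geq L$, then $|v_\mp|\leq Ce^{-2\mu L+\mu L/100}$ and $v_\pm$ is bounded. In both cases $|v_+v_-|\leq Ce^{-7\mu L/4}$. Where $0<\eta<1$ we have $\gamma_0y\geq3L$ and $|z-LP_0|\geq(k^2/\kappa-M-1)L$. For small $\delta$, \eqref{eq:rough} and \eqref{eq:apex} show that the two interpolated functions differ there by $O(e^{-1.8L})$. This proves \eqref{eq:err}.

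Proposition \ref{prop:glue}, with $\nu=7\mu/4$ and $\nu'=3\mu/2$, gives nondegenerate six-end solutions $u_{L,\alpha}$. Let $\vartheta(L,\alpha)$ be the vertical component of the end close to $(1,0)$. It is a continuous function.

\subsection{The deflection}
We now show that $\vartheta:=\vartheta(L,0)\neq0$ for large $L$. Let $u=u_{L,0}$ and
\[
y_*:=ML/k,\qquad d_*:=kL-\kappa y_*\geq0.99\,\mu L,\qquad\tau^\pm:=(\pm\kappa,-k).
\]
Let $\Gamma_0$, $\Gamma_+$, $\Gamma_-$ be the half-lines issuing from $(0,y_*)$ in the directions $(0,-1)$, $(k,\kappa)$, $(-k,\kappa)$. We choose $\mathcal V$ so that $\Phi$ is the identity near them. On these half-lines $\eta=0$. By the trace theorem, $u-\bar u$ and its gradient are $O(e^{-3\mu L/2})$ in $L^2$ there. We write $\simeq$ for equality up to $O(e^{-2.4\mu L}+e^{-2kL})$.

Apply the divergence theorem to $T\tau^\pm$ in the region between $\Gamma_0$ and $\Gamma_\pm$. This region contains one nearly horizontal end and one end within $e^{-3\mu L/2}$ of $\tau^\pm$. The left horizontal end is exactly $(-1,0)$. Adding the two identities gives
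\begin{equation}\label{eq:flux}
2\kappa I_0+I_++I_-\simeq c_0(2+2\kappa-k\vartheta),
\end{equation}
where
\[
I_0:=\int_{\Gamma_0}\tfrac12u_y^2-\tfrac12u_x^2+W(u),\qquad I_\pm:=\int_{\Gamma_\pm}T\tau^\pm\cdot\tau^\pm .
\]

Parametrize $\Gamma_+$ by arclength $n\geq0$. With $b:=k^2-\kappa^2$, we have $d_+=d_*-n$ and $d_-=d_*+bn$. The derivatives of $d_+$ and $d_-$ along $\tau^+$ are $0$ and $2k\kappa$. By \eqref{eq:rough}, $u=H(d_+)+\varphi$, where $\varphi=-ae^{-d_-}$ up to an error that is $O(e^{-3\mu L/2})$ in $L^2(\Gamma_+)$ together with its gradient. Expand $I_+$ in powers of $\varphi$.
\begin{itemize}
\item The term of order zero is $\int_{-\infty}^{d_*}H'^2\simeq c_0-\frac12a^2e^{-2d_*}$.
\item The linear term is the boundary term $H'(d_*)\varphi(0)\simeq-a^2e^{-2d_*}$.
\item In the quadratic term we may replace $W''(H(d_+))$ by $1$. This leaves
\[
\tfrac12a^2e^{-2d_*}\,\frac{b^2-4k^2\kappa^2+1}{2b}=\tfrac12ba^2e^{-2d_*}.
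\]
\end{itemize}
The cubic remainder is negligible. The same computation applies to $\Gamma_-$, so
\begin{equation}\label{eq:Ipm}
I_\pm\simeq c_0-(1+\kappa^2)a^2e^{-2d_*}.
\end{equation}

On $\Gamma_0$ we have $\bar u_x=0$, so the term $u_x^2$ is negligible. Put $p_0(y):=-a\chi(y)e^{-kL+\kappa y}$ and $r=r(L,\cdot)$. Then $u=H(y)+2(p_0+r)$ up to $O(e^{-3\mu L/2})$ in $H^1(\Gamma_0)$. The linear term in the expansion of $I_0$ is a boundary term of size $O(e^{-y_*})$. Hence
\[
I_0\simeq c_0+2\int_{-\infty}^{y_*}(p_0+r)_y^2+W''(H)(p_0+r)^2\,dy .
\]
The part of the last integral that is quadratic in $p_0$ is $\simeq\frac{1+\kappa^2}{2\kappa}a^2e^{-2d_*}$. In the mixed part we integrate by parts and use $Sp_0=-ae^{-kL}(k^2\chi e^{\kappa y}+h)$. By \eqref{eq:r}, the contributions of $r$ on $[y_*,\infty)$ are negligible. We obtain
\begin{equation}\label{eq:I0}
I_0\simeq c_0+\frac{1+\kappa^2}\kappa a^2e^{-2d_*}+2\mathcal Q,
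\end{equation}
where
\[
\mathcal Q:=\int_\R r_y^2+W''(H)r^2\,dy-2ae^{-kL}\Big(k^2m(L)+\int_\R hr\,dy\Big).
\]
When \eqref{eq:Ipm} and \eqref{eq:I0} are inserted in \eqref{eq:flux}, the terms in $e^{-2d_*}$ cancel. What remains is
\[
c_0k\vartheta\simeq-4\kappa\mathcal Q .
\]

In case (I), \eqref{eq:r} and Lemma \ref{lem:alt} give $|m(L)|\leq Ce^{\kappa y_*-\mu L}$. By \eqref{eq:small} we have $\kappa y_*\leq(k-\mu-c)L$. Therefore
\[
\mathcal Q=a_1^2\mu^2e^{-2\mu L}(1+o(1)).
\]
In case (II),
\[
\mathcal Q=2a^2k\kappa\mathcal R\,Le^{-2kL}+O(e^{-2kL}).
\]
In both cases $\mathcal Q$ dominates the error, so $\vartheta(L,0)\neq0$ for large $L$.

\begin{proof}[Proof of Proposition \ref{prop:open}]
Since $\vartheta(L,0)\to0$, there are large $L_1<L_2$ with $\vartheta(L_1,0)\neq\vartheta(L_2,0)$. By continuity there is an open interval contained in $\vartheta([L_1,L_2],\alpha)$ for all sufficiently small $\alpha$. The two lower ends are close to the independent vectors $\tau^\pm$, so the balancing condition determines them from the other four. Thus $(\alpha,\vartheta)$ are local coordinates on the set of balanced six-tuples, and the ends of the solutions $u_{L,\alpha}$ fill an open set. Label the upper ends $\omega_2,\omega_3$ and the lower ends $\omega_4,\omega_5$.
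\end{proof}

\section{Proof of Theorems \ref{thm:net} and \ref{thm:poly}}\label{sec:alg}

Call a cone \emph{basic} if it is the cone of a nondegenerate six-end solution. This class is invariant under rotations. We compute in the free abelian group generated by the symbols $[\omega]$.

\begin{lemma}\label{lem:alg}
Assume that $W$ is not sine-Gordon.
\begin{itemize}
\item[(a)] There is $K_0=K_0(W)$ such that every $[\omega]+[\omega']$ is congruent modulo $2$ to a sum of at most $K_0$ basic cones.
\item[(b)] If $\CC$ is a balanced cone with an even number of terms, there is a sum $\Lambda$ of lines through $0$ such that $\CC+\Lambda$ is a sum of basic cones and lines.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a tuple $(\omega_j^0)$ in the open set of Proposition \ref{prop:open}. The maps $(\omega_2,\omega_3)\mapsto\omega_2+\omega_3$ and $(\omega_4,\omega_5)\mapsto\omega_4+\omega_5$ are local diffeomorphisms there. For $w$ near $\omega_2^0+\omega_3^0$ let $\mathbf F(w):=[\omega_2]+[\omega_3]$, where $\omega_2+\omega_3=w$. Similarly let $\mathbf F'(w'):=[\omega_4]+[\omega_5]+[\omega^0_6]$, where $\omega_4+\omega_5+\omega_6^0=-w'$. Then
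\[
[\omega]+\mathbf F(w)+\mathbf F'(\omega+w)
\]
is basic for all $\omega$ in a small arc $J$ around $\omega_1^0$ and all $w$ in a small disc. Shrink $J$, and let $v=\omega'-\omega$ be a chord of $J$. Comparing the cones for $(\omega',w)$ and for $(\omega,w+v)$, we see that
\begin{equation}\label{eq:rel}
[\omega']-[\omega]-\big(\mathbf F(w+v)-\mathbf F(w)\big)\quad\text{is a difference of two basic cones}
\end{equation}
for all $w$ in a fixed smaller disc.

(a) The vector $v/2$ is also a chord of $J$, say $v/2=\sigma'-\sigma$. Take \eqref{eq:rel} for $(\omega,\omega',w)$, and subtract \eqref{eq:rel} for $(\sigma,\sigma',w)$ and for $(\sigma,\sigma',w+v/2)$. The terms $\mathbf F$ cancel. So
\[
[\omega']-[\omega]-2([\sigma']-[\sigma])
\]
is a signed sum of six basic cones. This proves (a) for $\omega,\omega'\in J$. Any two directions are joined by a bounded number of rotated copies of $J$, and (a) follows.

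(b) Let $G$ be the quotient of our group by the basic cones and the lines $[\omega]+[-\omega]$. By \eqref{eq:rel}, the class of $\mathbf F(w+v)-\mathbf F(w)$ in $G$ does not depend on $w$ when $v$ is a chord of $J$. Every small vector is a sum of two small chords, so the same holds for all small $v$. Call this class $A(v)$. The map $A$ is additive near $0$, and hence extends to a homomorphism $A:\R^2\to G$. By \eqref{eq:rel}, $[\omega]-A(\omega)$ is constant on $J$.

Each rotated copy of $J$ has such a homomorphism. When two copies overlap, their homomorphisms agree on the chords of the overlap, and these chords generate $\R^2$. So there are a single homomorphism $A$ and an element $g\in G$ with
\[
[\omega]=A(\omega)+g\quad\text{in }G,\qquad\text{for all }\omega\in\mathbb S^1 .
\]
The relation $[\omega]+[-\omega]=0$ gives $2g=0$. A balanced cone $\CC$ with an even number of terms is therefore zero in $G$. This means that $\CC+\mathbf Q=\mathbf P$, where $\mathbf P$ and $\mathbf Q$ are sums of basic cones and lines. Let $\mathbf Q^*$ be $\mathbf Q$ rotated by $\pi$. Then $\Lambda:=\mathbf Q+\mathbf Q^*$ is a sum of lines, and $\CC+\Lambda=\mathbf P+\mathbf Q^*$.
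\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:net}]
Adding lines does not affect (i). So (ii) implies (i) by \cite{HT}.

Assume (i). The two half-lines that start at the endpoints of a segment and point into it add up to that segment plus a line. Hence
\[
\sum_z(z+\CC_z)=V+\Lambda_0
\]
for a finite sum $\Lambda_0$ of lines. Apply Lemma \ref{lem:alg}(b) to each $\CC_z$. We obtain a sum of lines $\Lambda$ such that $V+\Lambda$, and hence also $V+2\Lambda$, is a sum of translated basic cones and lines. A line is the cone of the nondegenerate solution $H(t)$. Proposition \ref{prop:sum} now gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Modulo $2$, a segment is the sum of two half-lines with the same direction, starting at its two endpoints. So $\partial E$ is congruent to a sum of $2n$ half-lines, an even number of which start at each vertex. Group them in pairs at each vertex and apply Lemma \ref{lem:alg}(a). We obtain a sum $V$ of at most $K_0n$ translated basic cones whose odd part is $\partial E$. Proposition \ref{prop:sum} gives solutions $u_\eps\to\ind_E$ with
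\[
\limsup_{\eps\to0}\mathcal P_\eps(u_\eps)\leq c_0\mu_V(\overline\Omega)\leq6c_0K_0n\diam\Omega.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:gamma} and \ref{thm:zero}}\label{sec:gamma}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
At each endpoint $z$ of a side, let $\CC_z$ be the sum of the tangent half-lines of the sides ending there. By Lemma \ref{lem:alg}(a), $\CC_z$ is congruent modulo $2$ to a sum of basic cones. Add the tangent line of each of these sides twice, and call the result $\mathbf P_z$. Then $\mathbf P_z-\CC_z$ is a cone with even multiplicities. In $z+\mathbf P_z$, replace the half-lines of $\CC_z$ by the sides themselves. The resulting system of curves consists of the sides and at most $C(W)n$ half-lines, and its odd part is $\partial E$.

Move each basic cone and each line by a small generic rigid motion. Perturb the sides slightly in $W^{2,2}$, so that they stay attached to their cones and are straight near their endpoints. We can also arrange that all other intersections are transversal double points, near which both curves are straight. Call the new system $\mathcal N$. It bounds a set $E'$ that is close to $E$ in $L^1(\Omega)$. At every vertex $P$ its tangent cone is the cone of a multiple-end solution $U_P$; at the double points this follows from Theorem \ref{thm:four}.

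We construct a recovery sequence for $E'$ in the standard way (compare \cite{BP}). Near $P$ take $u_\eps=\pm U_P((z-P)/\eps)$. Along an edge take $u_\eps=H(\mathsf d/\eps+b)$, where $\mathsf d$ is the signed distance to the edge. The smooth function $b$ is constant along normals, is constant near each endpoint, and matches the profiles of the solutions there. Elsewhere take $u_\eps=\ind_{E'}$. These definitions agree up to $O(e^{-c/\eps})$ on fixed overlaps, where we interpolate. Near the vertices \eqref{eq:ACeps} holds exactly. Along the edges,
\[
\eps\Delta u_\eps-\frac{W'(u_\eps)}\eps=H'\Delta\mathsf d+\eps\big(H'\Delta b+H''|\nabla b|^2\big).
\]
Hence
\[
\limsup_{\eps\to0}\Et(u_\eps)\leq c_0\int_{\mathcal N\cap\overline\Omega}1+|\mathbf H_{\mathcal N}|^2\,d\mathcal H^1 .
\]
Each half-line contributes at most $c_0\diam\Omega$. We let the perturbation tend to zero and use the lower semicontinuity of the upper $\Gamma$-limit.
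\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Let $\mathcal S$ be the family of symmetric differences of finitely many strips. Each member of $\mathcal S$ is a phase of a sum of lines. By Proposition \ref{prop:sum}, it is the limit of entire solutions with bounded energy in $\Omega$. By a diagonal argument, it suffices to approximate $E$ in $L^1(\Omega)$ by members of $\mathcal S$.

We use the theorem of Davies \cite{Da}: a measurable plane set can be covered by a family of lines whose union has the same Lebesgue measure as the set.

Let $F\in\mathcal S$ and $Z:=\Omega\cap(E\triangle F)$, and suppose that $|Z|>0$. Choose a compact set $Z'\subset Z$ with $|Z'|\geq\frac34|Z|$. Cover $Z'$ by lines as in Davies' theorem, and let $O$ be an open set containing these lines with $|O\setminus Z'|\leq\frac18|Z|$. Each of the lines lies in an open strip whose intersection with $\Omega$ is contained in $O$. Finitely many of these strips cover $Z'$.

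Keep each of these strips independently with probability $1/2$, and let $F'$ be the symmetric difference of those kept. Every point of $Z'$ lies in $F'$ with probability $1/2$. So some choice satisfies $|F'\cap Z'|\geq\frac12|Z'|$. For this choice,
\[
|\Omega\cap(E\triangle F\triangle F')|\leq|Z|-\tfrac38|Z|+\tfrac18|Z|=\tfrac34|Z| .
\]
Iterating this step completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} G.~Bellettini and M.~Paolini. Approssimazione variazionale di funzionali con curvatura. \emph{Seminario di Analisi Matematica, Univ. Bologna}, 1993.
\bibitem{BCN} H.~Berestycki, L.~Caffarelli, and L.~Nirenberg. Further qualitative properties for elliptic equations in unbounded domains. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 25:69--94, 1997.
\bibitem{BMO} E.~Bretin, S.~Masnou, and \'E.~Oudet. Phase-field approximations of the Willmore functional and flow. \emph{Numer. Math.}, 131:115--171, 2015.
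\bibitem{CM} O.~Chodosh and C.~Mantoulidis. The $p$-widths of a surface. \emph{Publ. Math. IH\'ES}, 137:245--342, 2023.
\bibitem{CT} J.~M. Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.}, 34:251--270, 1973.
\bibitem{Da} R.~O. Davies. On accessibility of plane sets and differentiation of functions of two real variables. \emph{Proc. Cambridge Philos. Soc.}, 48:215--232, 1952.
\bibitem{DG} E.~De Giorgi. Some remarks on $\Gamma$-convergence and least squares method. In \emph{Composite media and homogenization theory (Trieste, 1990)}, pages 135--142. Birkh\"auser, 1991.
\bibitem{DT} P.~Deift and E.~Trubowitz. Inverse scattering on the line. \emph{Comm. Pure Appl. Math.}, 32:121--251, 1979.
\bibitem{DKP} M.~del Pino, M.~Kowalczyk, and F.~Pacard. Moduli space theory for the Allen--Cahn equation in the plane. \emph{Trans. Amer. Math. Soc.}, 365:721--766, 2013.
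\bibitem{ERR} S.~Esedo\=glu, A.~R\"atz, and M.~R\"oger. Colliding interfaces in old and new diffuse-interface approximations of Willmore-flow. \emph{Commun. Math. Sci.}, 12:125--147, 2014.
\bibitem{G1} C.~Gui. Hamiltonian identities for elliptic partial differential equations. \emph{J. Funct. Anal.}, 254:904--933, 2008.
\bibitem{G2} C.~Gui. Symmetry of some entire solutions to the Allen--Cahn equation in two dimensions. \emph{J. Differential Equations}, 252:5853--5874, 2012.
\bibitem{HT} J.~Hutchinson and Y.~Tonegawa. Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory. \emph{Calc. Var. Partial Differential Equations}, 10:49--84, 2000.
\bibitem{KLP} M.~Kowalczyk, Y.~Liu, and F.~Pacard. The space of 4-ended solutions to the Allen--Cahn equation in the plane. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 29:761--781, 2012.
\bibitem{KLPW} M.~Kowalczyk, Y.~Liu, F.~Pacard, and J.~Wei. End-to-end construction for the Allen--Cahn equation in the plane. \emph{Calc. Var. Partial Differential Equations}, 52:281--302, 2015.
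\bibitem{LW} Y.~Liu and J.~Wei. Classification of finite Morse index solutions to the elliptic sine-Gordon equation in the plane. \emph{Rev. Mat. Iberoam.}, 38:355--432, 2022.
\bibitem{MaMe} Y.~Martel and F.~Merle. Description of two soliton collision for the quartic gKdV equation. \emph{Ann. of Math.}, 174:757--857, 2011.
\bibitem{MM} L.~Modica and S.~Mortola. Un esempio di $\Gamma^-$-convergenza. \emph{Boll. Un. Mat. Ital. B}, 14:285--299, 1977.
\bibitem{Mu} L.~Mugnai. Gamma-convergence results for phase-field approximations of the 2D-Euler Elastica Functional. arXiv:1009.5826, 2010.
\bibitem{NT} Y.~Nagase and Y.~Tonegawa. A singular perturbation problem with integral curvature bound. \emph{Hiroshima Math. J.}, 37:455--489, 2007.
\bibitem{RR} A.~R\"atz and M.~R\"oger. A new diffuse-interface approximation of the Willmore flow. arXiv:1910.14373, 2019.
\bibitem{RS} M.~R\"oger and R.~Sch\"atzle. On a modified conjecture of De Giorgi. \emph{Math. Z.}, 254:675--714, 2006.
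\end{thebibliography}
\end{document}
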